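\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Tr}{Tr}

\title{Strong convergence of random permutations\\ with coefficients of exponential dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

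\begin{document}
\maketitle

\begin{abstract}
We consider a noncommutative polynomial in independent uniform $n\times n$ permutation matrices, with deterministic $D\times D$ coefficients. We prove that its norm on the complement of the constant vectors is asymptotic to the norm of the same polynomial in the regular representation of the free group whenever $\log D=o(n)$. Previously this was known for quasi-polynomial $D$. The statement fails for $\log D$ of order $n\log n$, so that the largest admissible dimension is $\exp(n^{1+o(1)})$. The proof rests on (i) an Ihara--Bass formula with matrix weights, which lets us centre the permutations inside random blocks of bounded size, and (ii) a bound on moments of order proportional to $n$ of the resulting nonbacktracking matrix.
\end{abstract}

\section{Introduction}

This paper is about how large the coefficients of a polynomial in random permutation matrices may be before its norm ceases to be predicted by the free group. A family of random matrices converges strongly if the norm of every fixed polynomial in the family converges to the norm of a limiting operator. Haagerup and Thorbj{\o}rnsen \cite{HT} proved this for Gaussian matrices, and Bordenave and Collins \cite{BC19} for random permutations. The latter result contains Friedman's theorem \cite{Fri} on the second eigenvalue of random regular graphs.

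Pisier \cite{Pis14} raised the problem of letting the dimension $D$ of the coefficients grow with the dimension $n$ of the random matrices. It received much attention after Hayes \cite{Hay} reduced the Peterson--Thom conjecture to the Gaussian case with $D=n$. Finding the optimal range of $D$ is among the open problems of the survey \cite{vH}. For Haar unitaries, the range $D\le\exp(n^\alpha)$ was obtained in \cite{BC23} for a small $\alpha>0$, and enlarged in \cite{MdlS}. Chen, Garza-Vargas and van Handel \cite{CGV} then reached $D=e^{o(n)}$ for Gaussian matrices, and the same range up to logarithms in the exponent for the classical compact groups.

For permutations much less is known. To our knowledge the best result is that of \cite{BC23}, which allows quasi-polynomial $D$. There is a concrete reason for the difference. With polynomially small probability the permutations have a common fixed point, which creates an outlier. Thus a bound on the expected number of outliers, such as the one in \cite{CGTV}, cannot absorb a superpolynomial factor $D$. The tangle-free method of \cite{Bor,BC19,BC23} removes such events, but it controls walks of polylogarithmic length, whereas walks of length at least of order $\log D$ are needed.

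We prove strong convergence for permutations in the range $D=e^{o(n)}$. Since it fails for some $D=e^{O(n\log n)}$, this determines the optimal value of $\log D$ up to a logarithmic factor. We do not remove that factor.

Our strategy comes from the work of Benaych-Georges, Bordenave and Knowles \cite{BBK} on sparse matrices with independent entries. They use a weighted Ihara--Bass formula to turn a bound on the spectral radius of a nonbacktracking matrix into the positivity of a Hermitian matrix, and they obtain the bound from high moments. Our proof has the same two parts.
\begin{enumerate}
\item[(i)] Theorem \ref{thm:IB} compares a polynomial of degree one with a nonbacktracking matrix $B$ from which certain subspaces have been projected out. We apply it after grouping the edges of each permutation into random blocks of bounded size, and we project out the block averages. Given the blocks, the entries of $B$ are centred, and they are independent from block to block. The error is not small in norm. It is, however, small on the extremal eigenvector of the polynomial, because that vector is determined before the blocks are drawn.
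\item[(ii)] Theorem \ref{thm:rho} bounds the spectral radius of $B$ through $\E\Tr B^{*s}B^s$, with $s$ proportional to $n$. We regard $B$ as an operator on functions of the block variables. Because its walks do not backtrack, they leave a trail of blocks on which the function depends. A sparse random sample of these blocks hardly disturbs the operator, but it confines the walk to a small subset of the graph. Small subsets are close to forests, on which a power of $B$ is a contraction whatever the value of $D$.
\end{enumerate}

Several ingredients have precedents. Weighted Ihara--Bass formulas appear in \cite{WF,BBK}, and versions with matrix weights built from the free resolvent in \cite{BC19,BC23}. Resampling edges of a regular graph is central to \cite{BKY}, and the moment method for independent signs on a fixed sparse graph to \cite{MOP}. Bandeira, Kunisky, Nizi\'c-Nikolac, Pesenti and Wang \cite{BKNPW} bound random matrices by restricting the associated operators on Fock spaces to low-order subspaces, and (ii) takes the same point of view. The splitting of walks in Lemma \ref{lem:small} is the one behind the inequalities of Haagerup and Buchholz \cite{Haa,Buc}, and orientations are used to bound spectral radii in \cite{DM}. As far as we know, the centring in random blocks and the localization by sampling are new.

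In summary, the paper makes the following contributions.
\begin{enumerate}
\item It shows that the optimal dimension of the coefficients for random permutations is $\exp(n^{1+o(1)})$.
\item It shows that, outside one exceptional event that does not depend on the coefficients, outliers are exponentially unlikely. Hence strong convergence holds simultaneously for all coefficients of dimension $o(\sqrt n)$, even those chosen in view of the permutations.
\item It gives asymptotically optimal spectral bounds for lifts of exponentially large graphs by a bounded number of random permutations, and for products of $o(n/\log n)$ random Schreier graphs.
\item The argument uses no earlier strong convergence theorem. In particular, it is a short proof of the theorems of Friedman (in the permutation model) and of Bordenave and Collins.
\end{enumerate}

\section{Main results}

We write $[n]=\{1,\dots,n\}$, $\rho(X)$ for the spectral radius of $X$, and $\preceq$ for the usual order on Hermitian operators. Fix $r\ge2$ and put $\cI=\{\pm1,\dots,\pm r\}$. Let $\F$ be the free group on $g_1,\dots,g_r$, with $g_{-i}=g_i^{-1}$, unit $e$, word length $|g|$ and left regular representation $\lambda$.

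Let $\pi_1,\dots,\pi_r$ be independent uniform permutations of $[n]$, where $n\ge2$, and set $\pi_{-i}=\pi_i^{-1}$. The matrices $U_i\delta_x=\delta_{\pi_i(x)}$ define a representation $U$ of $\F$ on $\C^n$. Its restriction to the orthogonal complement $\one^\perp$ of the constants is denoted by $U^0$.

A \emph{polynomial of degree at most $d$ and dimension $D$} is a formal sum $P=\sum_{|g|\le d}a_g\,g$ with $a_g\in M_D(\C)$. It is \emph{self-adjoint} if $a_{g^{-1}}=a_g^*$ for all $g$. For a unitary representation $u$ of $\F$ we set
\[
P(u)=\sum_{|g|\le d}a_g\otimes u(g).
\]
Each $a_g$ is a block of $P(\lambda)$, so that $\|a_g\|\le\|P(\lambda)\|$. Our main result is the following.

\begin{theorem}\label{thm:main}
For all $r\ge2$, $d\ge1$ and $\varepsilon>0$ there are $C,c>0$ and events $\cE_n$, determined by $\pi_1,\dots,\pi_r$, with $\P(\cE_n^c)\le C/n$ and the following property. For every $D\ge1$ and every deterministic polynomial $P$ of degree at most $d$ and dimension $D$,
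\[
\P\Bigl(\cE_n\cap\Bigl\{\bigl|\|P(U^0)\|-\|P(\lambda)\|\bigr|>\varepsilon\|P(\lambda)\|\Bigr\}\Bigr)\le CDe^{-cn}.
\]
\end{theorem}

\begin{corollary}\label{cor:threshold}
Let $P_n$ be nonzero deterministic polynomials of bounded degree and of dimension $D_n$. If $\log D_n=o(n)$ then
\[
\frac{\|P_n(U^0)\|}{\|P_n(\lambda)\|}\longrightarrow1\qquad\text{in probability.}
\]
On the other hand, there are $P_n$ of degree one with $\log D_n=O(n\log n)$ for which this ratio always equals $r/\sqrt{2r-1}>1$.
\end{corollary}

\begin{proof}
The first claim is immediate from Theorem \ref{thm:main}. The second is the standard obstruction (compare \cite{Pis14}). Let $a_i$ be the direct sum of the matrices $U^0(g_i)$ over all $(n!)^r$ values of the permutations, and let $P_n=\sum_{i\in\cI}a_ig_i$. Then $P_n(U^0)$ contains the summand $\sum_iU^0(g_i)\otimes U^0(g_i)$. Since $U^0$ is real orthogonal, $U^0\otimes U^0$ has an invariant vector, and so $\|P_n(U^0)\|=2r$. By Fell's absorption principle and Kesten's theorem \cite{Kes},
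\begin{equation}\label{eq:kesten}
\Bigl\|\sum_{i\in\cI}a_i\otimes\lambda(g_i)\Bigr\|=2\sqrt{2r-1}\qquad\text{for all unitaries $a_i$ with $a_{-i}=a_i^*$.}
\end{equation}
This gives the stated ratio.
\end{proof}

\begin{corollary}\label{cor:uniform}
For all $r,d,\varepsilon$ there are $C,c>0$ such that, with probability at least $1-C/n$, the inequality $\|P(U^0)\|\le(1+\varepsilon)\|P(\lambda)\|$ holds simultaneously for all $P$ of degree at most $d$ and dimension at most $c\sqrt n$.
\end{corollary}

\begin{proof}
By padding with zeros, it suffices to treat $D=\lfloor c\sqrt n\rfloor$. With the norm $\|P(\lambda)\|$, the polynomials form a space of real dimension $O(D^2)$. For fixed $\eta\in(0,1)$, its unit sphere has an $\eta$-net of size $e^{O(D^2)}$. Apply Theorem \ref{thm:main} with accuracy $\eta$ to each point of the net; the event $\cE_n$ is the same for all of them. For small $c$, a union bound shows that the linear map $P\mapsto P(U^0)$ has norm at most $(1+\eta)/(1-\eta)$ with probability at least $1-C/n$.
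\end{proof}

\begin{remark}
The order $1/n$ of $\P(\cE_n^c)$ is optimal in general. With probability of this order, $\pi_1$ and $\pi_2$ have a common fixed point. Then $P=g_1+g_{-1}+g_2+g_{-2}$ has $\|P(U^0)\|=4$, while $\|P(\lambda)\|=2\sqrt3$.
\end{remark}

We next state the two results behind Theorem \ref{thm:main}. The elements of $\cH=[n]\times\cI$ are called \emph{half-edges}. We identify $\C^D\otimes\C^{\cH}$ with $\bigoplus_{i\in\cI}\C^D\otimes\C^n$, and view operators on it as $\cH\times\cH$ matrices with entries in $M_D(\C)$.

\begin{definition}\label{def:weights}
Let $\kappa>1$ and $\theta=1-\kappa^{-2}$. Given $(w_i)_{i\in\cI}$ in $M_D(\C)$, put $w_g=w_{i_s}\cdots w_{i_1}$ for a reduced word $g=g_{i_s}\cdots g_{i_1}$. The family $w$ is \emph{$\kappa$-admissible} if $w_{-i}=w_i^*$ and $\|w_i\|<1$ for all $i$, and
\begin{equation}\label{eq:decay}
\Bigl\|\sum_{|g|=s}w_g^*w_g\Bigr\|^{1/2}\le\kappa\theta^s\qquad(s\ge0).
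\end{equation}
Since $w_g^*=w_{g^{-1}}$, the sum in \eqref{eq:decay} also equals $\sum_{|g|=s}w_gw_g^*$.
\end{definition}

\begin{definition}\label{def:B}
Orthogonal projections $(\Pi_i)_{i\in\cI}$ on $\C^n$ are \emph{compatible} if $U_i\Pi_i=\Pi_{-i}U_i$ for all $i$. Put $V_i=U_i(1-\Pi_i)$. The \emph{nonbacktracking matrix} of $w$ and $(\Pi_i)$ is
\begin{equation}\label{eq:B}
B_{(y,j),(x,i)}=\one_{j\ne-i}\,V_i(y,x)\,w_i.
\end{equation}
\end{definition}

The first result is deterministic.

\begin{theorem}\label{thm:IB}
Let $\kappa>1$, and let $P$ be a self-adjoint polynomial of degree at most one with $\kappa^{-1}\preceq P(\lambda)\preceq1$. There is a $\kappa$-admissible family $w$ of the same dimension, depending only on $P$, such that for all permutations and all compatible projections,
\[
\rho(B)<1\quad\Longrightarrow\quad P(U)\succeq-\frac12\sum_{i\in\cI}1\otimes\Pi_i.
\]
\end{theorem}

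We apply it to the following random projections.

\begin{definition}\label{def:cells}
Let $2\le k\le n$. Fix a partition of $[n]$ into intervals $I_1,\dots,I_{n'}$ with sizes between $k$ and $2k$. Let $(\tau_i)_{i\in\cI}$ be $2r$ independent uniform permutations of $[n]$, and realize the $\pi_i$ as $\pi_i=\tau_{-i}\tau_i^{-1}$. The sets $\tau_i(I_j)$ are called \emph{cells}. Let $\Pi_i$ be the orthogonal projection onto the vectors that are constant on each of $\tau_i(I_1),\dots,\tau_i(I_{n'})$.
\end{definition}

The permutations $\pi_1,\dots,\pi_r$ so obtained are independent and uniform. The projections are compatible, because $\pi_i$ maps $\tau_i(I_j)$ onto $\tau_{-i}(I_j)$.

\begin{theorem}\label{thm:rho}
For all $r,k\ge2$ and $\kappa>1$ there are $C,c>0$ and events $\cG_n$, determined by the cells, with $\P(\cG_n^c)\le C/n$ and the following property. For every $D\ge1$ and every deterministic $\kappa$-admissible $w$ of dimension $D$, the nonbacktracking matrix of $w$ and the projections of Definition \ref{def:cells} satisfies
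\[
\P\bigl(\cG_n\cap\{\rho(B)\ge1\}\bigr)\le CDe^{-cn}.
\]
\end{theorem}

\subsection{Overview of proofs}

Section \ref{sec:graphs} contains the applications to graphs. Theorem \ref{thm:IB} is proved in Section \ref{sec:IB}, where the weights $w_i$ are read off from the inverse of $P(\lambda)$. Theorem \ref{thm:rho} is proved in Section \ref{sec:rho}. Its core is Proposition \ref{prop:moment}, which rests on three facts: a fixed power of $B$ contracts vectors with small support (Lemma \ref{lem:small}); it therefore contracts functions that depend on many blocks near the current half-edge and on few blocks in total (Lemma \ref{lem:localize}); and a nonbacktracking walk produces such functions most of the time (Lemma \ref{lem:trail}). In Section \ref{sec:main} we combine the two theorems for polynomials of degree one, and pass to higher degree by linearization.

In the proofs of Theorems \ref{thm:main} and \ref{thm:rho} we assume that $n$ is large. For bounded $n$, one may take the events to be empty and increase $C$.

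\section{Application to Schreier graphs}\label{sec:graphs}

\subsection{Lifts of large graphs}

Let $H$ be a graph on $[D]$ of maximal degree at most $2r$. Orient its edges and colour them with $1,\dots,r$, so that every vertex has at most one incoming and one outgoing edge of each colour. This is possible by Petersen's $2$-factor theorem, applied to a $2r$-regular multigraph containing $H$. Form an $n$-lift of $H$ by using the same permutation $\pi_i$ on all edges of colour $i$. Let $\varrho(H)$ be the norm of the adjacency operator of the universal cover of $H$.

\begin{corollary}\label{cor:lift}
For all $r$ and $\varepsilon>0$ there is $C$ such that, if $n\ge C\log D$, then with probability at least $1-C/n$ every new eigenvalue of this lift has modulus at most $\varrho(H)+\varepsilon$.
\end{corollary}

\begin{proof}
Let $a_i$ be the partial permutation matrix of colour $i$, let $a_{-i}=a_i^*$, and put $P=\sum_ia_ig_i$. The new eigenvalues are those of $P(U^0)$. The operator $P(\lambda)$ is the adjacency operator of a graph on $[D]\times\F$ that covers $H$. This graph maps locally injectively to the Cayley tree of $\F$, so it is a forest. Hence $\|P(\lambda)\|=\varrho(H)\le2r$, and Theorem \ref{thm:main} applies.
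\end{proof}

\begin{remark}
The corollary would be false if each edge received its own permutation. Let $H$ consist of $n^4$ disjoint copies of $K_4$. The lift of each copy then has a component isomorphic to $K_4$ with probability at least $n^{-3}$, independently of the other copies. So with high probability $3>2\sqrt2=\varrho(H)$ is a new eigenvalue.
\end{remark}

\subsection{Products of random Schreier graphs}

Let $U^{(1)},\dots,U^{(s)}$ be independent copies of $U$. Consider the $2r$-regular graph on $[n]^s$ with adjacency matrix
\[
A=\sum_{i\in\cI}U_i^{(1)}\otimes\cdots\otimes U_i^{(s)}.
\]

\begin{corollary}
For all $r$ and $\varepsilon>0$ there are $C,c>0$ such that, if $s\le cn/\log n$, then with probability at least $1-Cs/n$ the norm of $A$ on the complement of the constants is at most $2\sqrt{2r-1}+\varepsilon$.
\end{corollary}

\begin{proof}
The complement of the constants is the orthogonal sum over $j\in[s]$ of the invariant spaces $(\C^n)^{\otimes(j-1)}\otimes\one^\perp\otimes(\C\one)^{\otimes(s-j)}$. On the $j$-th space, $A$ is a polynomial in the $j$-th copy of $U^0$. Its coefficients are unitaries of dimension $n^{j-1}$, independent of that copy. Condition on them, apply Theorem \ref{thm:main} and \eqref{eq:kesten}, and sum the failure probabilities over $j$.
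\end{proof}

\section{Comparison of $P(U)$ and $B$ and proof of Theorem \ref{thm:IB}}\label{sec:IB}

\subsection{An Ihara--Bass formula with matrix weights}

Let $S:\C^D\otimes\C^n\to\C^D\otimes\C^{\cH}$ be given by $Sf=(f)_{i\in\cI}$. For a Hermitian $Y$ on $\C^D\otimes\C^{\cH}$ with $\|Y\|<1$, set
\[
B(Y)=(SS^*-1)Y,\qquad K(Y)=1-S^*Y(1+Y)^{-1}S.
\]
When $Y$ exchanges the two halves of each edge of a graph and multiplies by a scalar weight, $K(Y)$ is the matrix $M(1)-H(1)$ of \cite[Lemma 4.1]{BBK}. The continuity argument below is that of \cite[Proposition 4.2]{BBK}.

\begin{lemma}\label{lem:IB}
If $\rho(B(Y))<1$ then $K(Y)$ is positive definite.
\end{lemma}

\begin{proof}
We have $1-B(Y)=\bigl(1-SS^*Y(1+Y)^{-1}\bigr)(1+Y)$. Replace $Y$ by $tY$ and use the identity $\det(1-XX')=\det(1-X'X)$. This gives
\[
\det(1-tB(Y))=\det(1+tY)\det K(tY)\qquad(0\le t\le1).
\]
The left side does not vanish. Thus $K(tY)$ is a continuous family of invertible Hermitian matrices, and it starts at $K(0)=1$.
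\end{proof}

\subsection{Choice of the weights and proof of Theorem \ref{thm:IB}}

\begin{lemma}\label{lem:weights}
Let $P$ be as in Theorem \ref{thm:IB}. There are a matrix $G_0\succeq1$ in $M_D(\C)$ and a $\kappa$-admissible $w$ such that
\begin{equation}\label{eq:normalform}
G_0^{1/2}PG_0^{1/2}=1+\sum_{i\in\cI}w_i^*w_i(1-w_i^*w_i)^{-1}-\sum_{i\in\cI}w_i(1-w_i^*w_i)^{-1}g_i.
\end{equation}
\end{lemma}

\begin{proof}
Let $G_0$ be the $(e,e)$ block of $P(\lambda)^{-1}$, so that $1\preceq G_0\preceq\kappa$. Write the left side of \eqref{eq:normalform} as $a_0-\sum_ia_ig_i$. Let $X$ be its value at $\lambda$, and let $G=X^{-1}$. Both $X$ and $G$ have spectrum in $[\kappa^{-1},\kappa]$ and commute with right translations. Moreover, $G(z,z)=1$ for all $z\in\F$.

Define $w_i=G(g_i,e)$. Then $w_{-i}=w_i^*$. Compressing the inequality $G\succeq\kappa^{-1}$ to $\{e,g_i\}$ gives $\|w_i\|\le1-\kappa^{-1}$.

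Consider the tree on $\F$ with edges $\{z,g_iz\}$. Let $T$ be a component of the complement of a vertex $z$, and let $y\notin T$. The equations $(XG)(x,y)=0$ for $x\in T$ read
\[
X_T\,G(\cdot,y)|_T=-X(\cdot,z)|_T\,G(z,y),
\]
where the compression $X_T$ is invertible. Comparing with the case $y=z$, we obtain
\begin{equation}\label{eq:markov}
G(x,y)=G(x,z)G(z,y)\qquad(x\in T).
\end{equation}
In particular, $G(g,e)=w_g$.

Next, $G=\kappa^{-1}\sum_{j\ge0}(1-X/\kappa)^j$ and $\|1-X/\kappa\|\le\theta$. The terms with $j<s$ do not contribute to the column $(G(g,e))_{|g|=s}$. This column therefore has norm at most $\kappa^{-1}\theta^s/(1-\theta)=\kappa\theta^s$, which is \eqref{eq:decay}.

Finally, by \eqref{eq:markov}, the entries $(e,e)$ and $(e,g_j)$ of $XG=1$ are
\[
a_0-\sum_ia_i^*w_i=1,\qquad \Bigl(a_0-\sum_{i\ne j}a_i^*w_i\Bigr)w_j^*=a_j^*.
\]
Hence $(1+a_j^*w_j)w_j^*=a_j^*$, that is, $a_j=w_j(1-w_j^*w_j)^{-1}$. Inserting this into the first equation gives the value of $a_0$ in \eqref{eq:normalform}.
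\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:IB}]
Take $w$ and $G_0$ from Lemma \ref{lem:weights}. Define the Hermitian matrix $W$ by $(W\varphi)_{-i}=(w_i\otimes U_i)\varphi_i$. Then $W^2=\bigoplus_iw_i^*w_i\otimes1$, so $\|W\|<1$. From $W(1+W)^{-1}=(W-W^2)(1-W^2)^{-1}$ and \eqref{eq:normalform} we get
\[
K(W)=(G_0^{1/2}\otimes1)\,P(U)\,(G_0^{1/2}\otimes1).
\]
By compatibility, $\Pi=\bigoplus_i1\otimes\Pi_i$ commutes with $W$. So $Y=W(1-\Pi)$ is Hermitian, and $B(Y)$ is the matrix \eqref{eq:B}. Suppose that $\rho(B)<1$. By Lemma \ref{lem:IB} and the inequality $x/(1+x)\le1/2$ on $(-1,1)$,
\[
K(W)=K(Y)-S^*\Pi W(1+W)^{-1}\Pi S\succeq-\frac12S^*\Pi S=-\frac12\sum_i1\otimes\Pi_i.
\]
Conjugate by $G_0^{-1/2}\otimes1$ and use $G_0^{-1}\preceq1$.
\end{proof}

\section{Estimate of $\rho(B)$ and proof of Theorem \ref{thm:rho}}\label{sec:rho}

Throughout this section, constants depend on $r$, $k$ and $\kappa$ only. Theorem \ref{thm:rho} will follow from this moment bound.

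\begin{proposition}\label{prop:moment}
There are integers $m,N\ge1$, constants $C,c_0>0$, and events $\cG_n$ determined by the cells, with $\P(\cG_n^c)\le C/n$, such that the following holds on $\cG_n$. For every deterministic $\kappa$-admissible $w$ of dimension $D$ and every positive multiple $\ell$ of $N$ with $m\ell\le c_0n$,
\[
\E\bigl[\Tr (B^{m\ell})^*B^{m\ell}\bigm|\text{\rm cells}\bigr]\le2rnD\,4^{-\ell}.
\]
\end{proposition}

\subsection{The graph of blocks}

For $i\in[r]$ and $j\in[n']$, the \emph{block} $\beta=(i,j)$ is the set of half-edges
\[
\bigl(\tau_i(I_j)\times\{i\}\bigr)\cup\bigl(\tau_{-i}(I_j)\times\{-i\}\bigr).
\]
The blocks partition $\cH$. Let $\omega_\beta:\tau_i(I_j)\to\tau_{-i}(I_j)$ be the restriction of $\pi_i$. Given the cells, the $\omega_\beta$ are independent uniform bijections.

For $i\in\cI$, the entry $V_i(y,x)$ vanishes unless $(x,i)$ and $(y,-i)$ lie in a common block $\beta=(|i|,j)$. In that case
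\begin{equation}\label{eq:centred}
V_i(y,x)=\one_{\pi_i(x)=y}-\frac1{|I_j|},
\end{equation}
which is a function of $\omega_\beta$ with mean zero.

Let $\Gamma$ be the bipartite multigraph whose \emph{nodes} are the points of $[n]$ and the blocks, and whose edge set is $\cH$. The edge $(x,i)$ joins $x$ to the block containing $(x,i)$. Thus $\Gamma$ is determined by the cells. Its degrees are at most $\Delta=4kr$.

A \emph{walk of length $s$} is a sequence of half-edges $h_u=(x_u,i_u)$, $0\le u\le s$, such that for each $u\in[s]$ we have $i_u\ne-i_{u-1}$, and $h_{u-1}$ and $h_u'=(x_u,-i_{u-1})$ lie in a common block $\beta_u$. We say that the walk \emph{crosses} $\beta_1,\dots,\beta_s$. Starting from $x_0$, it traverses the $2s+1$ edges
\[
h_0,\ h_1',\ h_1,\ \dots,\ h_s',\ h_s
\]
of $\Gamma$, and consecutive edges in this list are distinct. Its \emph{weight} is
\begin{equation}\label{eq:weight}
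w_{i_{s-1}}\cdots w_{i_0}\prod_{u=1}^sV_{i_{u-1}}(x_u,x_{u-1}),
\end{equation}
a matrix of norm at most one. The entry $(B^s)_{h',h}$ is the sum of the weights of the walks of length $s$ from $h$ to $h'$. At most $\Delta^s$ walks of length $s$ start at a given half-edge, and at most $\Delta^s$ end there. We also have $\|B\|\le\|SS^*-1\|\le2r$.

We now fix the parameters. Choose, in this order, positive integers $m$ and $q$, a number $t\in(0,1)$, and positive integers $L$ and $N$, such that with $M=(2m+1)\Delta^m$,
\begin{gather}
4rm\kappa^2\theta^{m-1}\le\frac1{32},\qquad \frac Mq\le\frac1{32},\label{eq:par1}\\
(2\Delta)^m\sqrt{2mt}\le\frac1{32},\qquad (2r)^m(1-t)^{L/2}\le\frac1{32},\label{eq:par2}\\
\bigl(8(2r)^m\bigr)^{2L/N}\le2.\label{eq:par3}
\end{gather}
Put $R=mN$. Let $Z$ be the set of half-edges from which some walk of length at most $R$ crosses a block twice.

\begin{lemma}\label{lem:sparse}
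There are $\delta,C>0$ such that the following two properties hold with probability at least $1-C/n$.
\begin{enumerate}
\item[\rm(a)] Every set $E$ of at most $\delta n$ edges of $\Gamma$ touches at least $q|E|/(q+1)$ nodes.
\item[\rm(b)] $|Z|\le\delta n/(2M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A potential edge of $\Gamma$ is an event of the form $\{x\in\tau_i(I_j)\}$. Revealing the values $\tau_i^{-1}(x)$ one at a time, we see that $u\le n/2$ distinct potential edges are all present with probability at most $(4k/n)^u$. There are at most $(r+1)n$ nodes, and $v$ nodes span at most $v^2$ potential edges. Hence, for $v\le u\le n/2$, the expected number of sets of $v$ nodes that span at least $u$ edges is at most
\begin{equation}\label{eq:count}
\binom{(r+1)n}v\binom{v^2}u\Bigl(\frac{4k}n\Bigr)^u\le C_1^v\Bigl(\frac{12kv}n\Bigr)^{u-v},\qquad C_1=36k(r+1).
\end{equation}

Define $\delta$ by $C_1(12k\delta)^{1/q}=1/2$. If (a) fails, then some $v$ nodes span at least $u=\lfloor(1+1/q)v\rfloor+1$ edges, where $u\le\delta n$. Since $u-v-1\ge\max(0,v/q-1)$, the right side of \eqref{eq:count} is at most
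\[
C_1^v\,\frac{12kv}n\,(12k\delta)^{v/q-1}=\frac{v2^{-v}}{\delta n}.
\]
Summing over $v$, we find that (a) fails with probability at most $2/(\delta n)$.

If $(x,i)\in Z$, then $x$ is within distance $2R$ of a cycle of $\Gamma$ with at most $2R$ edges. Here two parallel edges count as a cycle. By \eqref{eq:count} with $u=v$, the expected number of nodes on such cycles is bounded. Since the degrees are bounded, so is $\E|Z|$. Markov's inequality gives (b).
\end{proof}

Let $\cG_n$ be the event that (a) and (b) hold. Until the end of the proof of Proposition \ref{prop:moment}, we fix cells for which $\cG_n$ occurs. Then $B=B(\omega)$ is a function of $\omega=(\omega_\beta)$.

\subsection{Vectors with small support}

For $\Lambda\subset\cH$, let $\one_\Lambda$ be the corresponding coordinate projection.

\begin{lemma}\label{lem:small}
For every $\omega$ and every $\Lambda\subset\cH$ with $|\Lambda|\le\delta n/M$, we have $\|B(\omega)^m\one_\Lambda\|\le1/16$.
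\end{lemma}

\begin{proof}
Let $E$ be the set of edges traversed by the walks of length $m$ that start in $\Lambda$. Then $|E|\le M|\Lambda|\le\delta n$.

We first construct orientations of most of $E$. Take $q$ copies of each edge of $E$ and $q+1$ copies of each node. By (a) and Hall's theorem, the copies of the edges can be matched to distinct copies of their endpoints. This yields a bipartite multigraph between $E$ and the nodes, with degree $q$ on $E$ and at most $q+1$ on the nodes. By K\H{o}nig's edge-colouring theorem, it splits into $q+1$ matchings. For each matching, orient every matched edge away from the node to which it is matched. We obtain $q+1$ oriented subsets of $E$. In each of them all out-degrees are at most one, and every edge of $E$ is missing from exactly one of them.

Let $O$ be one of these subsets, and set
\[
B_O=\one_O(SS^*-1)\one_OY\one_O,
\]
with $Y=W(1-\Pi)$ as in Section \ref{sec:IB}. Then $\|B_O\|\le2r$, and the powers of $B_O$ are sums over the walks all of whose edges lie in $O$. Call an edge of such a walk \emph{forward} if it is traversed according to its orientation, and \emph{backward} otherwise. A backward edge is never followed by a forward edge, because the node between them would have two distinct outgoing edges.

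Let $O_+$ consist of the edges of $O$ oriented towards their block, and let $O_-=O\setminus O_+$. The edges $h_u$ of a walk are traversed towards their block. Therefore $\one_{O_+}B_O\one_{O_-}=0$. With $B_\pm=\one_{O_\pm}B_O\one_{O_\pm}$, it follows that
\begin{equation}\label{eq:updown}
B_O^m=B_+^m+B_-^m+\sum_{s=0}^{m-1}B_-^{m-1-s}\,\bigl(\one_{O_-}B_O\one_{O_+}\bigr)\,B_+^s.
\end{equation}

Let $s\ge1$. The walks contributing to $B_+^s$ use forward edges only, so at most one of them starts at any given half-edge. Hence $B_+^s(B_+^s)^*$ is block diagonal. Its block at $h$ is the sum of $XX^*$ over the weights $X$ of those walks that end at $h$. We bound this by the same sum over all walks of length $s$ ending at $h$. For fixed labels $i_0,\dots,i_{s-1}$, the squares of the scalar factors in \eqref{eq:weight} sum to at most one, since each row of each $V_i$ has norm at most one. The block is thus at most $\sum_{|g|=s}w_gw_g^*$, and \eqref{eq:decay} gives $\|B_+^s\|\le\kappa\theta^s$.

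Similarly, the walks contributing to $B_-^s$ use backward edges only, so at most one of them ends at any given half-edge. The same argument, applied to $(B_-^s)^*B_-^s$ and the columns of the $V_i$, gives $\|B_-^s\|\le\kappa\theta^s$. By \eqref{eq:updown} and \eqref{eq:par1},
\[
\|B_O^m\|\le2\kappa\theta^m+2rm\kappa^2\theta^{m-1}\le\frac1{32}.
\]

A walk of length $m$ from $\Lambda$ is contained in all but at most $2m+1$ of the $q+1$ subsets. Hence
\[
B^m\one_\Lambda-\frac1{q+1}\sum_OB_O^m\one_\Lambda
\]
is a sum over walks in which each weight is multiplied by a number in $[0,(2m+1)/q]$. By the Schur test, its norm is at most $(2m+1)\Delta^m/q\le1/32$.
\end{proof}

\subsection{Localization by sampling}

Let $\cL$ be the Hilbert space of functions $F(\omega)$ with values in $\C^D\otimes\C^{\cH}$, with $\|F\|^2=\E_\omega|F(\omega)|^2$. From now on, $B$ also denotes multiplication by $B(\omega)$ on $\cL$. The norm of a multiplication operator is the maximum over $\omega$ of the matrix norms. So $\|B\|\le2r$ and Lemma \ref{lem:small} remain valid on $\cL$.

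Let $\E_\beta$ be the orthogonal projection on $\cL$ that averages over $\omega_\beta$. For a set $A$ of blocks, put
\[
Q_A=\prod_{\beta\in A}(1-\E_\beta)\prod_{\beta\notin A}\E_\beta.
\]
This is the usual Hoeffding decomposition. The space $\cL$ is the orthogonal sum of the spaces $\cL_{h,A}=\one_{\{h\}}Q_A\cL$.

By \eqref{eq:centred}, one step of a walk across a block $\beta$ acts as multiplication by a matrix-valued function $b(\omega_\beta)$ of mean zero. It commutes with $\E_{\beta'}$ for $\beta'\ne\beta$, and $\E_\beta b\E_\beta=0$. Therefore
\begin{equation}\label{eq:rule}
Q_{A'}\,b\,Q_A\ne0\quad\Longrightarrow\quad A\triangle A'\subset\{\beta\}\ \text{ and }\ \beta\in A\cup A'.
\end{equation}

For $h=(x,i)$, let $\cN(h)$ be the set of blocks within distance $2R$ of $x$ in $\Gamma$. A given block belongs to $\cN(h)$ for at most $\Delta^{2R+2}$ half-edges $h$. Set
\[
c_0=\frac{\delta}{2M\Delta^{2R+2}}.
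\]

\begin{definition}
A pair $(h,A)$ is \emph{anchored} if $h\in Z$ or $|A\cap\cN(h)|\ge L$. Let $\Theta_1$ be the projection onto the sum of the $\cL_{h,A}$ with $(h,A)$ anchored and $|A|\le c_0n$. Let $\Theta_0$ be the projection onto the sum of the $\cL_{h,A}$ with $(h,A)$ not anchored.
\end{definition}

\begin{lemma}\label{lem:localize}
We have $\|B^m\Theta_1\|\le1/8$.
\end{lemma}

\begin{proof}
Let $\mu_A$ be the law of the random subset $T\subset A$ that keeps each block of $A$ independently with probability $t$. Let $v_A=\sqrt{\mu_A}$. This is a unit vector in the space $\mathcal K$ of square-summable functions of a set of blocks $T$. We have $\langle v_A,v_{A'}\rangle=(1-t)^{|A\triangle A'|/2}$, and so
\begin{equation}\label{eq:hellinger}
\|v_A-v_{A'}\|^2\le2t\,|A\triangle A'|.
\end{equation}
Define an isometry $\Phi:\cL\to\cL\otimes\mathcal K$ by
\[
\Phi F=\sum_AQ_AF\otimes v_A=\sum_TF_T\otimes\delta_T,\qquad F_T=\sum_A\sqrt{\mu_A(T)}\,Q_AF.
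\]

We first show that $\Phi$ almost commutes with $B^m$. We have
\[
\Phi B^mF-(B^m\otimes1)\Phi F=\sum_{A,A'}Q_{A'}B^mQ_AF\otimes(v_{A'}-v_A).
\]
View this operator as a block matrix from $\bigoplus\cL_{h,A}$ to $\bigoplus\cL_{h',A'}\otimes\mathcal K$, and expand $B^m$ into walks. By \eqref{eq:rule}, a walk from $h$ to $h'$ contributes only if $A\triangle A'$ is contained in the set of blocks that it crosses. By \eqref{eq:hellinger}, its contribution then has norm at most $\sqrt{2mt}$. For fixed $(h,A)$ there are at most $\Delta^m$ walks, and for each of them at most $2^m$ sets $A'$. The same count holds for fixed $(h',A')$. The Schur test and \eqref{eq:par2} give
\begin{equation}\label{eq:commute}
\|\Phi B^m-(B^m\otimes1)\Phi\|\le(2\Delta)^m\sqrt{2mt}\le\frac1{32}.
\end{equation}

Now let $F=\Theta_1F$ have norm one. We show that the functions $F_T$ essentially have small support. Put
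\[
\Lambda_T=Z\cup\{h:\cN(h)\cap T\ne\emptyset\}.
\]
If $F_T\ne0$ then $|T|\le c_0n$. In that case $|\Lambda_T|\le\delta n/M$, by (b) and the choice of $c_0$. For an anchored pair $(h,A)$, the $\mu_A$-probability that $h\notin\Lambda_T$ is at most $(1-t)^L$. By orthogonality,
\[
\sum_T\|\one_{\cH\setminus\Lambda_T}F_T\|^2=\sum_{h,A}\|\one_{\{h\}}Q_AF\|^2\,\mu_A(\{T:h\notin\Lambda_T\})\le(1-t)^L.
\]
Apply Lemma \ref{lem:small} to the functions $\one_{\Lambda_T}F_T$, and the bound $\|B^m\|\le(2r)^m$ to the remainders. Since $\sum_T\|F_T\|^2=1$, we obtain
\[
\|(B^m\otimes1)\Phi F\|\le\frac1{16}+(2r)^m(1-t)^{L/2}\le\frac3{32}.
\]
Together with \eqref{eq:commute}, this gives $\|B^mF\|=\|\Phi B^mF\|\le1/8$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:moment} and Theorem \ref{thm:rho}}

It remains to show that unanchored pairs occur rarely along a walk. Here we use the centring together with the nonbacktracking property. A walk that was allowed to backtrack could erase its trail by crossing each block twice in succession.

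\begin{lemma}\label{lem:trail}
If $2L\le mj\le R$, then for all $\sigma_1,\dots,\sigma_{j-1}\in\{0,1\}$,
\[
\Theta_0B^m\Theta_{\sigma_{j-1}}B^m\cdots\Theta_{\sigma_1}B^m\Theta_0=0.
\]
\end{lemma}

\begin{proof}
Put $s=mj$. Insert the decomposition $\cL=\bigoplus\cL_{h,A}$ before and after each factor $B$. The projections $\Theta_0$ and $\Theta_1$ are diagonal in this decomposition. The product is therefore a sum of terms of the form
\[
Q_{A_s}b_sQ_{A_{s-1}}\cdots Q_{A_1}b_1Q_{A_0},
\]
where $b_1,\dots,b_s$ are the steps of a walk $h_0,\dots,h_s$, and neither $(h_0,A_0)$ nor $(h_s,A_s)$ is anchored.

Suppose that such a term is nonzero. Since $h_0\notin Z$ and $s\le R$, the crossed blocks $\beta_1,\dots,\beta_s$ are distinct. By \eqref{eq:rule}, $\beta_u$ lies in $A_{u-1}$ or in $A_u$, and no step other than the $u$-th can add or remove it. Hence $\beta_u\in A_0\cup A_s$. Also, every $\beta_u$ lies in both $\cN(h_0)$ and $\cN(h_s)$. Thus
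\[
s\le|A_0\cap\cN(h_0)|+|A_s\cap\cN(h_s)|<2L,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:moment}]
Let $F$ be a unit vector that does not depend on $\omega$, so that $F=Q_\emptyset F$. By \eqref{eq:rule}, each factor $B$ increases $|A|$ by at most one. Since $m\ell\le c_0n$, only sets with $|A|\le c_0n$ occur, and hence
\[
B^{m\ell}F=\sum_{\sigma\in\{0,1\}^\ell}B^m\Theta_{\sigma_\ell}\cdots B^m\Theta_{\sigma_1}F.
\]
Split $[\ell]$ into $\ell/N$ intervals of length $N$, and consider a nonzero term. By Lemma \ref{lem:trail}, two zeros of $\sigma$ in the same interval are at distance less than $2L/m\le2L$. So $\sigma$ has at most $2L\ell/N$ zeros. By Lemma \ref{lem:localize}, the bound $\|B^m\Theta_0\|\le(2r)^m$, and \eqref{eq:par3},
\[
\|B^{m\ell}F\|\le2^\ell\,8^{-\ell}\bigl(8(2r)^m\bigr)^{2L\ell/N}\le2^{-\ell}.
\]
Square this bound and sum it over an orthonormal basis of $\C^D\otimes\C^{\cH}$, which has $2rnD$ elements.
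\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rho}]
Take $\ell=N\lfloor c_0n/(mN)\rfloor$. If $\rho(B)\ge1$ then $\Tr(B^{m\ell})^*B^{m\ell}\ge1$. By Markov's inequality and Proposition \ref{prop:moment},
\[
\P\bigl(\cG_n\cap\{\rho(B)\ge1\}\bigr)\le2rnD\,4^{-\ell}\le CDe^{-cn}.\qedhere
\]
\end{proof}

\section{General polynomials: proof of Theorem \ref{thm:main}}\label{sec:main}

Write $s_+(X)$ for the maximum of the spectrum of a self-adjoint operator $X$, and $\pi=(\pi_1,\dots,\pi_r)$. The upper bound in Theorem \ref{thm:main} is a consequence of the following one-sided statement.

\begin{proposition}\label{prop:upper}
For all $r$, $d$ and $\varepsilon\in(0,1]$ there are $C,c>0$ and events $\cE_n'$, determined by $\pi$, with $\P(\cE_n')\ge1-C/n$, such that the following holds. For every deterministic self-adjoint $P$ of degree at most $d$ and dimension $D$ with $\|P(\lambda)\|\le1$,
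\[
\P\bigl(\cE_n'\cap\{s_+(P(U^0))>s_+(P(\lambda))+\varepsilon\}\bigr)\le CDe^{-cn}.
\]
\end{proposition}

\begin{proof}
Suppose first that $d=1$. Set $\kappa=6/\varepsilon$, $k=\lceil12r/\varepsilon\rceil$ and
\[
P'=\frac13\Bigl(s_+(P(\lambda))+\frac\varepsilon2-P\Bigr).
\]
Then $\kappa^{-1}\preceq P'(\lambda)\preceq1$. Let $w$ be the family given by Theorem \ref{thm:IB} for $P'$, and let $B$ and $\cG_n$ be as in Theorem \ref{thm:rho}. Define
\[
\cE_n'=\bigl\{\P(\cG_n^c\mid\pi)\le1/4\bigr\}.
\]
This event does not depend on $P$, and its complement has probability at most $4\P(\cG_n^c)\le C/n$.

Fix a value of $\pi$ in $\cE_n'$ for which $s_+(P(U^0))>s_+(P(\lambda))+\varepsilon$. Choose a unit vector $f\in\C^D\otimes\one^\perp$, depending only on $\pi$ and $P$, such that
\begin{equation}\label{eq:witness}
\langle f,P'(U)f\rangle<-\varepsilon/6.
\end{equation}
Given $\pi$, each $\tau_i$ is uniform. Hence $\E[\Pi_i\mid\pi]$ commutes with all permutation matrices. It fixes the constants and has trace $n'\le n/k$. On $\one^\perp$ it is therefore the scalar $(n'-1)/(n-1)\le1/k$. Consequently,
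\[
\E\Bigl[\frac12\sum_{i\in\cI}\langle f,(1\otimes\Pi_i)f\rangle\Bigm|\pi\Bigr]\le\frac rk\le\frac\varepsilon{12}.
\]
With conditional probability at least $1/2$, the quantity inside this expectation is at most $\varepsilon/6$. In that case \eqref{eq:witness} and Theorem \ref{thm:IB} force $\rho(B)\ge1$. Thus
\[
\P\bigl(\cG_n\cap\{\rho(B)\ge1\}\bigm|\pi\bigr)\ge\frac14
\]
for every such $\pi$. By Theorem \ref{thm:rho}, the set of such $\pi$ has probability at most $4CDe^{-cn}$. This proves the case $d=1$.

We pass from degree $d$ to degree $2d$ by the linearization of \cite{Pis96,BC23}, which we recall. Let $\F_d=\{g:|g|\le d\}$ and $b=|\F_d|$. For $|z|\le2d$, let $\nu(z)\ge1$ be the number of pairs $(g,h)\in\F_d^2$ with $g^{-1}h=z$. Let $P=\sum a_zz$ be self-adjoint of degree at most $2d$, with $\|P(\lambda)\|\le1$. The block matrix
\[
\tilde a=\bigl(a_{g^{-1}h}/\nu(g^{-1}h)\bigr)_{g,h\in\F_d}
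\]
is Hermitian and has norm at most $b$. Let $c_h$ be the block column of $(\tilde a+b)^{1/2}$ with index $h$, padded with zeros to a square matrix, and let $P_1=\sum_{h\in\F_d}c_hh$. For every unitary representation $u$,
\[
P_1(u)^*P_1(u)=(P(u)+b^2)\oplus0.
\]
The self-adjoint dilation
\[
P_2=\begin{pmatrix}0&P_1\\P_1^*&0\end{pmatrix}
\]
has degree at most $d$ and dimension $2bD$. It satisfies
\[
s_+(P_2(u))=\|P_2(u)\|=\sqrt{s_+(P(u))+b^2}.
\]
In particular, $\|P_2(\lambda)\|\le2b$. Apply the statement for degree $d$ to $P_2/(2b)$, with accuracy $\eta=\varepsilon/(12b^2)$. Outside the resulting bad event, $\|P_2(U^0)\|\le\|P_2(\lambda)\|+2b\eta$. Squaring gives $s_+(P(U^0))\le s_+(P(\lambda))+12b^2\eta$, as required.
\end{proof}

A lower bound that is uniform in the coefficients is already known \cite{BC23}. We include a short proof of the form that we need.

\begin{lemma}\label{lem:lower}
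For all $r,d$ and $\varepsilon\in(0,1]$ there is an event $\cE_n''$, determined by $\pi$ and of probability at least $1-C/n$, on which $\|P(U^0)\|\ge(1-\varepsilon)\|P(\lambda)\|$ for all $P$ of degree at most $d$ and of any dimension.
\end{lemma}

\begin{proof}
Let $b=|\F_d|$ and $p=\lceil bd/\varepsilon\rceil$. Fix an end of the tree on $\F$ with edges $\{z,g_iz\}$. Let $\phi_z(g)=p^{-1/2}$ if $z$ is one of the first $p$ vertices of the ray from $g$ to that end, and $\phi_z(g)=0$ otherwise. Then $\sum_z\phi_z^2=1$ and
\[
1-|h|/p\le\sum_z\phi_z(hg)\phi_z(g)\le1\qquad(g,h\in\F).
\]
Regard the $\phi_z$ as multiplication operators. Estimating each monomial separately, we get
\[
\Bigl\|P(\lambda)-\sum_z\phi_zP(\lambda)\phi_z\Bigr\|\le\frac{bd}p\,\|P(\lambda)\|\le\varepsilon\|P(\lambda)\|.
\]
Each $\phi_z$ is supported in the ball of radius $p$ around $z$. By the Cauchy--Schwarz inequality and right invariance, the norm of $\sum_z\phi_zP(\lambda)\phi_z$ is at most that of the compression of $P(\lambda)$ to $\F_p$. So there is a unit vector $f$ supported in $\F_p$ with $\|P(\lambda)f\|\ge(1-\varepsilon)\|P(\lambda)\|$.

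Let $\cE_n''$ be the event that the basis vectors $U(g)\delta_x$, for $g\in\F_{p+d}$ and $x\in\{1,2\}$, are all distinct. Revealing the boundedly many relevant values of the permutations one at a time shows that it has probability at least $1-C/n$. On this event, the map
\[
\iota f'=\frac1{\sqrt2}\sum_gf'(g)\otimes U(g)(\delta_1-\delta_2)
\]
is an isometry from the vectors supported in $\F_{p+d}$ into $\C^D\otimes\one^\perp$. Since $P(U)\iota f=\iota P(\lambda)f$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\varepsilon\le1$ and $\|P(\lambda)\|=1$. Let $\cE_n=\cE_n'\cap\cE_n''$. The lower bound holds on $\cE_n$ by Lemma \ref{lem:lower}. For the upper bound, apply Proposition \ref{prop:upper} to the self-adjoint dilation of $P$. It has dimension $2D$, and the top of its spectrum in any representation $u$ is $\|P(u)\|$.
\end{proof}

\end{document}
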